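# Representations of mapping class groups below dimension $2^g$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a compact oriented surface of genus $g\ge4$. We prove that every projective representation of its mapping class group of dimension less than $2^g$ lifts to a linear representation on which the Torelli group acts unipotently. Over $\mathbb C$, the composition factors are algebraic representations of $\mathrm{Sp}_{2g}$. The bound $2^g$ is sharp for projective representations. This answers a question of Kaufmann, Salter, Zhang and Zhong. It also raises the lower bound for the dimension of a faithful representation from quadratic to exponential in $g$.

## 1. Introduction

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with any number of boundary components, and let $\widehat\Sigma$ be obtained by capping them with disks. Write $\mathrm{Mod}(\Sigma)$ for the mapping class group relative to the boundary. We call
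$$\mathcal I(\Sigma)=\ker\big(\mathrm{Mod}(\Sigma)\to \mathrm{Sp}(H_1(\widehat\Sigma;\mathbb Z))=\mathrm{Sp}_{2g}(\mathbb Z)\big)$$
the Torelli group. A group *acts unipotently* on a finite-dimensional module if all composition factors for that group are trivial.

### Previous results

The following results concern complex linear representations.

- For $g\ge3$, representations of dimension less than $2g$ are trivial (Franks–Handel [FH], Korkmaz [Ko]). Korkmaz classified dimension $2g$, and Kasahara [Ka] classified dimension $2g+1$ for $g\ge7$.
- Kaufmann, Salter, Zhang and Zhong [KSZZ] classified dimensions up to $3g-3$, for surfaces with at most one boundary component. Brevidelli [B] extended this to $4g-4$ for $g\geq4$.
- The best lower bound for the dimension of a faithful representation is $g(g-1)+1$, also due to Brevidelli [B].

Question 1.2 of [KSZZ] asks whether there are irreducible representations of dimension polynomial in $g$ that do not factor through $\mathrm{Sp}_{2g}(\mathbb Z)$. Question 1.1 there asks whether there are irreducible representations of dimension $d$ with $3g-2\le d<\binom{2g}2-1$. Related questions are raised in [B] and [Mo, Question 1.9].

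### New results

**Theorem A.** *Let $g\ge4$, let $F$ be an algebraically closed field, and let $\rho:\mathrm{Mod}(\Sigma)\to\mathrm{PGL}_d(F)$ be a homomorphism with $d<2^g$.*

1. *The homomorphism $\rho$ has a unique lift to $\mathrm{GL}_d(F)$.*
2. *In this lift, $\mathcal I(\Sigma)$ acts unipotently and every Dehn twist is unipotent.*
3. *If $F=\mathbb C$, every composition factor is the pullback of an irreducible algebraic representation of $\mathrm{Sp}_{2g}(\mathbb C)$. If $F$ has characteristic $p>0$, every composition factor factors through $\mathrm{Sp}_{2g}(\mathbb F_p)$.*

By uniqueness, (2) and (3) hold for every linear representation of dimension less than $2^g$. The theorem fails for $g=3$, because $\mathrm{Sp}_6(\mathbb F_2)$ has an irreducible complex representation of dimension $7$.

**Corollary.** *Let $g\ge4$ and work over $\mathbb C$.*

1. *Every irreducible representation of $\mathrm{Mod}(\Sigma)$ that does not factor through $\mathrm{Sp}_{2g}(\mathbb Z)$ has dimension at least $2^g$.*
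2. *Every faithful representation has dimension at least $2^g$.*
3. *The least dimension of a projective representation with no linear lift is exactly $2^g$. So is the least dimension of a nontrivial projective unitary representation.*
4. *Let $g\ge7$. The only irreducible representations of dimension less than $\binom{2g}2-1$ are $\mathbb C$ and $H=H_1(\widehat\Sigma;\mathbb C)$. If $\Sigma$ is closed, every representation in this range is a direct sum of copies of these two.*

Thus Question 1.2 of [KSZZ] has a negative answer, and so does Question 1.1 for $g\ge7$. We do not claim that $2^g$ is the optimal threshold for linear representations, and we do not decide whether mapping class groups are linear.

Theorem A rests on a result with no bound on the dimension. A *cut system* is a tuple of disjoint simple closed curves with connected complement; it need not be maximal. Write $T_c$ for the Dehn twist about $c$ and put $N_c=T_c-1$. The *degree* of a nonzero module $V$ is the largest $k$ such that $N_{a_1}\cdots N_{a_k}V\ne0$ for a cut system $(a_1,\dots,a_k)$.

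**Theorem B.** *Let $V$ be a finite-dimensional $F[\mathrm{Mod}(\Sigma)]$-module of degree $k$. If $g\ge2k+2$, then $\mathcal I(\Sigma)$ acts unipotently on $V$ and every Dehn twist is unipotent.*

The definition of degree is modelled on that of polynomial functors. Degree at most one corresponds to the order-2 unipotent representations studied in [B].

### Method

Our starting point is the way Funar and Kashaev [FK] identify the central extension arising in quantum Teichmüller theory. They normalize lifts of Dehn twists by the braid and lantern relations. Gervais' presentation then lets them read off the whole extension on subsurfaces of bounded type.

We apply this principle to an unknown representation and to subspaces invariant under a subsurface group (§3). Together with a dimension count, it shows that a projective representation of dimension less than $2^g$ is linear and has small degree (§4). Theorem B is proved in §§5–6. The use of subspaces invariant under subsurface groups goes back to [FH, Ko].

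## 2. Conventions and quoted facts

All modules are finite-dimensional over the algebraically closed field $F$. Two curves are *dual* if they meet transversely in one point. A regular neighbourhood of a dual pair is a *handle*. For a cut system $A$, let $\Sigma_A$ be the complement of an open regular neighbourhood of $A$. Mapping class groups of subsurfaces act through their images in $\mathrm{Mod}(\Sigma)$.

We use the change of coordinates principle freely. In particular, all cut systems of the same size are equivalent under $\mathrm{Mod}(\Sigma)$, as are all systems of $j$ disjoint dual pairs. Facts (F1)–(F3) are standard; see [FM, Chapters 3–5].

**(F1)** The stabilizer of an oriented nonseparating curve $a$ is the image of $\mathrm{Mod}(\Sigma_a)$. If $a,b$ are dual, then $T_aT_b(a)=b$, and $T_bT_a^2T_b$ reverses the orientation of $a$.

**(F2)** For $g\ge2$, $\mathrm{Mod}(\Sigma)$ is generated by twists about finitely many nonseparating curves, any two of which are disjoint or dual. The graph of nonseparating curves, with edges joining dual curves, is connected. For $g\ge3$, $\mathrm{Mod}(\Sigma)$ is perfect.

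**(F3)** Let $g\ge2$ and let $\Sigma'$ be obtained by capping one boundary component $\partial$. Then $\mathrm{Mod}(\Sigma)\to\mathrm{Mod}(\Sigma')$ is onto, and its kernel is a central extension of $\pi_1(\Sigma')$ by $\langle T_\partial\rangle$. A simple loop in $\pi_1(\Sigma')$ lifts to a map pushing $\partial$ along that loop, supported near the union of $\partial$ and the loop. Conjugation induces the natural action on $H_1(\Sigma')$.

**(F4)** (Gervais [Ge, Theorem B]; see also [FK, §2.2].) For $g\ge3$, $\mathrm{Mod}(\Sigma)$ has a presentation whose generators are the twists about all nonseparating curves, with these relations:

- all conjugation relations $T_aT_bT_a^{-1}=T_{T_a(b)}$;
- the lantern relation, on a four-holed sphere with connected complement, which equates a product of four twists with a product of three;
- the chain relation $(T_aT_bT_c)^4=T_dT_e$, on a two-holed torus with connected complement.

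**(F5)** (Church–Putman [CP, Proposition 4.5].) View a surface of genus $g\ge3$ with one boundary component as a disk with $g$ handles in a row. Join each handle to a base point by an arc, with the arcs otherwise disjoint. For $I\subset\{1,\dots,g\}$, let $X_I$ be a regular neighbourhood of the handles and arcs indexed by $I$. It has genus $|I|$ and one boundary component. Then the Torelli group is generated by the groups $\mathcal I(X_I)$ with $|I|=3$. After capping, these groups also generate the Torelli group of the closed surface.

**(F6)** (Gorin–Lin [GL].) The commutator subgroup of the braid group $\mathrm{Br}_6$ is perfect.

We also need the following standard consequence of (F1) and (F2).

**Lemma 2.1.** *If $g\ge2$ and $a,b$ are dual, then $\mathrm{Mod}(\Sigma_a)$ and $T_b$ generate $\mathrm{Mod}(\Sigma)$.*

*Proof.* By (F1), the subgroup $G$ they generate contains the stabilizer of the unoriented curve $a$ and an element taking $a$ to $b$. That stabilizer is transitive on curves dual to $a$. So the orbit $Ga$ contains all neighbours of $a$ in the graph of (F2), and hence all neighbours of each of its members. Thus $G$ is transitive on nonseparating curves and contains a stabilizer. ∎

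## 3. Normalized lifts and locality

In this section and the next, $g\ge4$ and $\rho:\mathrm{Mod}(\Sigma)\to\mathrm{PGL}(V)$ is a homomorphism, with $V\neq0$. We write $\tilde f$ for any lift of $\rho(f)$ to $\mathrm{GL}(V)$. The first lemma is the normalization of [FK], for an arbitrary projective representation.

**Lemma 3.1.** *There is a unique family of lifts $t_c$ of $\rho(T_c)$, indexed by nonseparating curves, that satisfies the lantern relation of (F4) and*
$$\tilde f\,t_c\,\tilde f^{-1}=t_{f(c)}\qquad\text{for all } f,c. \tag{1}$$
*Define the scalar $z$ by the lifted chain relation $(t_at_bt_c)^4=z\,t_dt_e$. Then $\rho$ has a linear lift if and only if $z=1$. In that case the lift is unique and sends $T_c$ to $t_c$.*

*Proof.* Fix a nonseparating curve $a$ and any lift $t_a$. The formula $\tilde ft_a\tilde f^{-1}=\chi(f)t_a$ defines a character $\chi$ of the stabilizer of $a$. It is trivial on $\mathrm{Mod}(\Sigma_a)$, which is perfect.

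Let $b$ be dual to $a$. Rescale a lift $t$ of $\rho(T_b)$ so that $t_att_a=tt_at$. This relation implies that $tt_a^2t$ commutes with $t_a$. By (F1), $\chi$ is trivial. Hence (1) defines a family of lifts, unique up to one common scalar.

The two sides of the lantern relation have lengths four and three, so exactly one choice of this scalar satisfies it. By (1), neither this choice nor $z$ depends on the subsurfaces used.

If $z=1$, then $T_c\mapsto t_c$ defines a lift by (F4). Conversely, any linear lift gives a family satisfying (1) and the lantern relation. It therefore equals ours, and $z=1$. ∎

By (1), the lifts for disjoint curves commute, and those for dual curves satisfy the braid relation. For a connected subsurface $R$, let $G(R)\subset\mathrm{GL}(V)$ be the group generated by the $t_c$ with $c$ nonseparating in $R$.

**Lemma 3.2 (locality).** *Let $R$ have genus at least $3$, and let $W$ be a nonzero $G(R)$-subquotient of $V$. Suppose that $t_a=t_b$ on $W$ for one dual pair $a,b$ in $R$. Then $G(R)$ acts trivially on $W$, and $z=1$.*

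*Proof.* Every element of $\mathrm{Mod}(R)$ has a lift in $G(R)$. So (1) gives $t_a=t_b$ on $W$ for every dual pair in $R$. By the connectivity in (F2), all generators of $G(R)$ act on $W$ by the same invertible operator $t$.

The surface $R$ contains both subsurfaces appearing in (F4). The lantern relation gives $t^4=t^3$, so $t=1$. The chain relation then gives $z=1$. ∎

## 4. Small dimension forces small degree

Over $\mathbb C$ the next lemma follows from [Fo]. We give a proof valid in every characteristic.

**Lemma 4.1.** *The group $\mathrm{Br}_6$ has no irreducible representation of dimension $2$ or $3$.*

*Proof.* Suppose the standard generators $\sigma_1,\dots,\sigma_5$ act irreducibly in dimension $2$ or $3$. All ordered pairs of adjacent generators are simultaneously conjugate, as are all ordered pairs of distinct nonadjacent generators. Adjacent generators do not commute in the representation, since otherwise the braid relations would make all generators equal.

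Thus $\sigma_1$ is not scalar. It is not a cyclic operator either, because its centralizer contains the noncommuting operators $\sigma_3,\sigma_4$. So the dimension is $3$, and $\sigma_i=\lambda+u_i$ with $u_i=v_i\otimes\phi_i$ of rank one.

Two commuting rank-one operators are proportional or have product zero. The operators $u_1,u_3$ are not proportional, since $\sigma_4$ commutes with only one of them. Hence $\phi_i(v_j)=0$ for $|i-j|\ge2$. For $|i-j|=1$ we have $\phi_i(v_j)\ne0$, since otherwise $u_iu_j=u_ju_i=0$ by conjugacy.

The $5\times5$ matrix $(\phi_i(v_j))$ is therefore tridiagonal with nonzero superdiagonal entries. Its rank is at least $4$, which is impossible in dimension $3$. ∎

Put $m=\lfloor g/2\rfloor\ge2$. Given disjoint dual pairs $(a_i,b_i)$ for $1\le i\le m$, put $D_i=t_{a_i}-t_{b_i}$. These operators commute.

**Proposition 4.2.** *If $D_1\cdots D_m\ne0$, then $\dim V\ge2^g$.*

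*Proof.* Choose disjoint subsurfaces $B_1,\dots,B_m$, each of genus two with one boundary component, such that $a_i,b_i\subset B_i$. The groups $G_i=G(B_i)$ commute with each other. The Humphries generators of $\mathrm{Mod}(B_i)$ are the twists about a chain of five curves. By (1), their lifts generate $G_i$, so $G_i$ is a quotient of $\mathrm{Br}_6$.

In the algebra spanned by $G_i$, let $J_i$ be the two-sided ideal generated by the elements $x-1$ with $x\in[G_i,G_i]$. The augmentation ideal of a perfect group equals its own square, so $J_i^2=J_i$ by (F6). Also $D_i\in J_i$, because $t_{a_i}$ and $t_{b_i}$ are conjugate in $G_i$.

It follows that $J=J_1\cdots J_m$ satisfies $J^2=J\ne0$. In particular $J$ is not nilpotent, so it acts nontrivially on some composition factor of $V$ under $G_1\times\dots\times G_m$. This factor is a tensor product $W_1\otimes\dots\otimes W_m$ of irreducible modules, none of dimension one. By Lemma 4.1 its dimension is at least $4^m$. This settles the case $g=2m$.

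Now let $g=2m+1$. Enlarge $B_m$ to a genus-three subsurface $B^+$ disjoint from the other $B_i$. Under $G_1\times\dots\times G_{m-1}\times G(B^+)$, the module $V$ has a composition factor
$$W_1\otimes\dots\otimes W_{m-1}\otimes W^+$$
such that $W_m$ occurs in $W^+|_{G_m}$.

Take a dual pair $a,b$ in $B^+\setminus B_m$. The operators $t_a,t_b$ do not commute on $W^+$. Otherwise they would be equal there, and $W^+$ would be trivial by Lemma 3.2. So the algebra $\mathrm{End}_{G_m}(W^+)$ is noncommutative.

A finite-dimensional $F$-algebra without nonzero nilpotent elements is a product of copies of $F$. Hence $\mathrm{End}_{G_m}(W^+)$ contains some $\phi\ne0$ with $\phi^2=0$. Since $W^+/\ker\phi\cong\operatorname{im}\phi\subset\ker\phi$, some irreducible $G_m$-module occurs at least twice in $W^+$.

If this repeated module has dimension greater than one, then $\dim V\ge2\cdot4^m$.

Otherwise, consider the composition factors of $V$ under $G_1\times\dots\times G_m$ whose only one-dimensional tensor factor is in position $m$. Their total dimension is at least $2\cdot4^{m-1}$. Every permutation of the $B_i$ is realized by a mapping class, so by (1) the same holds for each of the $m$ positions. Therefore
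$$\dim V\ge4^m+2m\cdot4^{m-1}\ge2\cdot4^m=2^g.\qquad∎$$

**Proposition 4.3.** *If $\dim V<2^g$, then $\rho$ has a linear lift, and the lift has degree at most $m-1$.*

*Proof.* By Proposition 4.2, $D_1\cdots D_m=0$. Let $j<m$ be maximal with $W=D_1\cdots D_jV\ne0$. The complement $R$ of the first $j$ handles has genus at least $g-m+1\ge3$. The space $W$ is $G(R)$-invariant and is killed by $D_{j+1}$. Lemma 3.2 gives $z=1$, so $\rho$ lifts.

We now show by induction on $i$ that
$$N_{a_1}\cdots N_{a_i}D_{i+1}\cdots D_m=0.$$
The case $i=0$ is known. Given the case $i-1$, the space
$$W'=N_{a_1}\cdots N_{a_{i-1}}D_{i+1}\cdots D_mV$$
is killed by $D_i$. It is invariant under $G(R')$, where $R'$ is the complement of the $m-1$ handles other than the $i$th. Lemma 3.2 gives $N_{a_i}W'=0$, which is the case $i$. The case $i=m$ is the degree bound. ∎

## 5. Capping the boundary

From now until the end of §6, $V$ is a linear representation. If $V$ has degree $k\le g-2$ and $A=(a_1,\dots,a_k)$ is a cut system, then
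$$\mathrm{Mod}(\Sigma_A)\text{ fixes }N_{a_1}\cdots N_{a_k}V\text{ pointwise.}\tag{2}$$
Indeed, by (F2) this group is generated by twists about curves that extend $A$ to a larger cut system.

**Lemma 5.1.** *Let $Y$ be a compact connected oriented surface of genus at least $2$, and let $a,b$ be dual curves in $Y$. Let $v$ be a vector in a $\mathrm{Mod}(Y)$-module. Suppose that $v$ is fixed by $\mathrm{Mod}(Y_a)$ and that $N_aN_bv=-v$. Then for every $f\in\mathcal I(Y)$, the vector $(f-1)v$ is fixed by $\mathrm{Mod}(Y)$.*

*Proof.* Choose the sign of the intersection form so that $T_c[d]=[d]+\langle c,d\rangle[c]$. Orient $a$. For an oriented nonseparating curve $c=h(a)$, put $v_c=hv$. This is well defined by (F1). We claim that
$$T_cv_d=v_d+\langle c,d\rangle v_c\tag{3}$$
whenever $c,d$ are equal, disjoint or dual.

Only the dual case needs proof. Orient $b$ as $T_aT_b(a)$; computing in homology gives $\langle b,a\rangle=1$. We have
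$$v_b=T_aT_bv=v+N_bv+N_aN_bv=N_bv.$$
Hence $T_bv_a=v_a+v_b$ and $T_av_b=v_b-v_a$. Every ordered pair of oriented dual curves is equivalent to $(b,a)$ or $(a,b)$, so (3) follows.

Choose oriented curves $c_1=a,c_2,\dots,c_r$ as in (F2). Let the free group on $\tau_1,\dots,\tau_r$ act on $F^r$ by
$$\tau_ie_l=e_l+\langle c_i,c_l\rangle e_i,$$
and map it onto $\mathrm{Mod}(Y)$ by $\tau_i\mapsto T_{c_i}$. Define linear maps by $p(e_l)=v_{c_l}$ and $q(e_l)=[c_l]\in H_1(\widehat Y;F)$. Both are equivariant. The free group fixes $\ker q$ pointwise, because $\tau_ix=x+\langle c_i,q(x)\rangle e_i$.

If a word $\tau$ represents $f\in\mathcal I(Y)$, then $\tau e_1-e_1\in\ker q$. Its image under $p$ is $(f-1)v$, which is therefore fixed. ∎

**Proposition 5.2.** *If $V$ is irreducible of degree $k\le g-2$, then $V$ factors through $\mathrm{Mod}(\widehat\Sigma)$.*

*Proof.* Call a nonzero vector $v$ *$j$-linear* if there are disjoint dual pairs $(a_i,b_i)$, $1\le i\le j$, such that

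- $v$ is fixed by $\mathrm{Mod}(\Sigma_A)$, where $A=(a_1,\dots,a_j)$;
- $N_{a_i}N_{b_i}v=-v$ for every $i$.

*Step 1: there is a $j$-linear vector with $j\le k$.*

Take $k$ disjoint dual pairs and put $U=N_{a_1}\cdots N_{a_k}V\ne0$. By (2), $N_{a_i}U=0$. Applying (2) with $b_i$ in place of $a_i$ gives $N_{b_i}^2\prod_{l\ne i}N_{a_l}=0$. Hence $N_{b_i}^2U=0$.

The operators $N_{a_i}N_{b_i}$ commute and preserve $U$. Let $v\in U$ be a common eigenvector, with eigenvalues $\lambda_i$. Since $T_{a_i}v=v$, the braid relation shows that $T_{b_i}$ fixes
$$T_{a_i}T_{b_i}v=(1+\lambda_i)v+N_{b_i}v.$$
Applying $N_{b_i}$ gives $(1+\lambda_i)N_{b_i}v=0$.

If $\lambda_i\ne-1$, then $T_{b_i}$ fixes $v$. By Lemma 2.1, $v$ is then fixed by $\mathrm{Mod}(\Sigma_{A\setminus a_i})$. Discarding such indices one at a time, we see that $v$ is $j$-linear for some $j\le k$.

*Step 2: capping one boundary component $\partial$.*

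Choose a $j$-linear vector $v$ with $j$ minimal. Let $\Sigma'$ be the surface with $\partial$ capped, and let $\Pi$ be the kernel of $\mathrm{Mod}(\Sigma)\to\mathrm{Mod}(\Sigma')$.

The group $\pi_1(\Sigma')$ is generated by simple loops that each meet at most one of the $j$ handles. To see this, take generators for the complement of the handles, and add two loops for each handle. By (F3), $\Pi$ is generated by $T_\partial$ and pushes along these loops.

The twist $T_\partial$ and the pushes that miss all the handles lie in $\mathrm{Mod}(\Sigma_A)$, so they fix $v$.

Let $f$ be a push that meets only the $i$th handle, and put $Y=\Sigma_{A\setminus a_i}$. Then $f\in\mathcal I(Y)$. By Lemma 5.1, the vector $u=(f-1)v$ is fixed by $\mathrm{Mod}(Y)$. For $l\ne i$, the map $f$ commutes with $T_{a_l}$ and $T_{b_l}$, so $N_{a_l}N_{b_l}u=-u$. If $u$ were nonzero it would be $(j-1)$-linear. Hence $u=0$.

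Thus the normal subgroup $\Pi$ fixes $v$. By irreducibility it acts trivially on $V$. As a $\mathrm{Mod}(\Sigma')$-module, $V$ has the same degree, so we may repeat the argument for the remaining boundary components. ∎

## 6. Proof of Theorem B

We use induction on $k$, for all surfaces at once. If $k=0$, the action is trivial by (F2).

Let $k\ge1$, so that $g\ge2k+2\ge k+3$. Passing to a subquotient does not increase the degree, so we may assume that $V$ is irreducible. By Proposition 5.2 we may also assume that $\Sigma$ is closed.

Choose subsurfaces
$$S_0\subset S_1\subset\dots\subset S_{g-1}\subset S_g=\Sigma,$$
where $S_h$ has genus $h$ and, for $h<g$, one boundary component. Let $R_h$ be the closure of $\Sigma\setminus S_h$.

Choose the usual Lickorish curves adapted to this sequence. There is a dual pair $a_i,b_i$ in $S_i\setminus S_{i-1}$ for each $1\le i\le g$. For $i<g$ there is also a curve $c_i\subset S_{i+1}\setminus S_{i-1}$, dual to $b_i$ and $b_{i+1}$ and disjoint from the other curves. The twists about the curves of index greater than $h$ generate $\mathrm{Mod}(R_h)$ [FM, §4.4].

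Put
$$a=a_g,\qquad b=b_g,\qquad L=S_{g-1},\qquad P=\mathrm{Mod}(\Sigma_a).$$

### Step 1: the Torelli group of $\Sigma_a$

**Lemma 6.1.** *The group $\mathcal I(\Sigma_a)$ acts unipotently on $V$. In particular, $T_a$ is unipotent.*

*Proof.* Let $K$ be the kernel of $P\to\mathrm{Mod}(\widehat{\Sigma_a})$. The group $\mathrm{Mod}(L)$ surjects onto the target. So
$$P=K\cdot\mathrm{Mod}(L),\qquad \mathcal I(\Sigma_a)=K\cdot\mathcal I(L).$$
As a $P$-module, $V$ has degree at most $k\le(g-1)-2$. By Proposition 5.2, $K$ acts trivially on its composition factors. It therefore suffices to prove that $\mathcal I(L)$ acts unipotently on $V$.

Let $E\subset\mathrm{End}(V)$ be the span of the image of $K$. We first show that $\mathcal I(L)$ acts unipotently on $E$ by conjugation.

Apply (F3) to the two boundary components of $\Sigma_a$. This gives $H_1(K;F)$ an invariant filtration whose successive quotients are quotients of $F$, $H_1(L;F)$, $F$ and $H_1(L;F)$. So $\mathcal I(L)$ acts unipotently on $H_1(K;F)$.

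Let $\mathfrak m\subset E$ be the image of the augmentation ideal of $F[K]$. It is nilpotent, because $K$ acts unipotently on $V$. Each $\mathfrak m^r/\mathfrak m^{r+1}$ is an equivariant quotient of $H_1(K;F)^{\otimes r}$. Unipotence is preserved by tensor products, quotients and extensions, so $\mathcal I(L)$ acts unipotently on $E$.

Now let $V'$ be the largest $\mathcal I(L)$-submodule of $V$ on which $\mathcal I(L)$ acts unipotently. It is stable under:

- $\mathrm{Mod}(L)$, which normalizes $\mathcal I(L)$;
- $T_b$, which commutes with $\mathcal I(L)$;
- $K$, because $EV'$ is an $\mathcal I(L)$-equivariant quotient of $E\otimes V'$.

By Lemma 2.1, $V'$ is a $\mathrm{Mod}(\Sigma)$-submodule.

Finally, $N_aV$ is a nonzero $\mathrm{Mod}(L)$-submodule of degree at most $k-1$. Since $g-1\ge2(k-1)+2$, the induction hypothesis gives $N_aV\subset V'$. Hence $V'=V$.

The last assertion holds because $T_a$ is the image of a boundary twist of $\Sigma_a$. ∎

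### Step 2: shrinking supports

Call a vector *$h$-supported* if it is fixed by $\mathrm{Mod}(R_h)$. An $h$-supported vector is also $(h+1)$-supported, and every vector is $g$-supported.

Put $U_j=N_{a_1}\cdots N_{a_j}V$, with $U_0=V$. By (2), all vectors of the nonzero space $U_k$ are $k$-supported.

**Lemma 6.2.** *If a $P$-submodule $M\subset V$ contains a nonzero $(k+2)$-supported vector, then it contains a nonzero $k$-supported vector.*

*Proof.* Choose $j\le k$ maximal such that $M\cap U_j$ contains a nonzero $(k+2+j)$-supported vector $w$. The value $j=0$ is allowed by hypothesis. If $j=k$, then $w\in U_k$ and we are done.

Suppose $j<k$, and put $h=k+2+j$. Then $h\le2k+1\le g-1$. We show that $w$ is $j$-supported, which suffices.

If it is not, then $N_xw\ne0$ for some Lickorish curve $x$ of index $i>j$. Since $w$ is $h$-supported, $i\le h$.

Let $Z$ be the surface $\overline{S_{h+1}\setminus S_j}$ cut along $a_{h+1}$. It is connected and lies in $\Sigma_a$, including when $h+1=g$. Both $x$ and $a_{j+1}$ lie in $Z$. Each has a dual curve in $Z$, so each is nonseparating in $Z$. Choose $f\in\mathrm{Mod}(Z)$ with $f(x)=a_{j+1}$.

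Elements of $\mathrm{Mod}(Z)$ preserve $M$. They also commute with $T_{a_1},\dots,T_{a_j}$ and with $\mathrm{Mod}(R_{h+1})$. Therefore
$$fN_xw=N_{a_{j+1}}fw$$
is a nonzero $(h+1)$-supported vector in $M\cap U_{j+1}$. This contradicts the maximality of $j$. ∎

### Step 3: a vector fixed by the Torelli group

Among the nonzero $k$-supported vectors, choose $v$ so that the $P$-module $M$ it generates has minimal dimension. Let
$$M'=\operatorname{span}\{(f-1)x: f\in\mathcal I(\Sigma_a),\ x\in M\}.$$
This is a $P$-submodule of $M$, and it is proper by Lemma 6.1. By minimality, $M'$ contains no nonzero $k$-supported vector. By Lemma 6.2, it contains no nonzero $(k+2)$-supported vector.

Since $k+2\le g-1$, we have $S_{k+2}\subset\Sigma_a$. For $f\in\mathcal I(S_{k+2})$, the vector $(f-1)v$ lies in $M'$ and is $(k+2)$-supported. It is therefore zero. Thus
$$v\text{ is fixed by }\mathcal I(S_{k+2})\text{ and by }\mathrm{Mod}(R_k).\tag{4}$$

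Choose the subsurfaces of (F5) so that $X_{\{1,\dots,k\}}=S_k$, and let $|I|=3$.

If $I$ is disjoint from $\{1,\dots,k\}$, then $X_I$ can be isotoped into $R_k$. So $\mathcal I(X_I)$ fixes $v$.

Otherwise $I\cup\{1,\dots,k\}$ lies in a set $I'$ with $k+2$ elements. The surface $X_{I'}$ has genus $k+2$, has one boundary component, and contains $S_k$. By change of coordinates in $R_k$, we have $X_{I'}=\varphi(S_{k+2})$ for some $\varphi\in\mathrm{Mod}(R_k)$. Hence
$$\mathcal I(X_I)\subset\varphi\,\mathcal I(S_{k+2})\,\varphi^{-1},$$
and this group fixes $v$ by (4).

By (F5), the normal subgroup $\mathcal I(\Sigma)$ fixes $v$. So it acts trivially on the irreducible module $V$. Separating twists lie in $\mathcal I(\Sigma)$, and nonseparating twists are unipotent by Lemma 6.1. This proves Theorem B. ∎

## 7. Theorem A, sharpness and consequences

### Proof of Theorem A

Lemma 3.1 and Proposition 4.3 give (1). The lift has degree $k\le\lfloor g/2\rfloor-1$, so Theorem B gives (2).

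Each composition factor is therefore a representation $\sigma$ of $\mathrm{Sp}_{2g}(\mathbb Z)$ in which transvections are unipotent. The remaining argument is standard; compare [KSZZ, §4].

Let $F=\mathbb C$. By superrigidity ([BMS, §16], [Ma]), every finite-dimensional complex representation $\sigma$ of $\mathrm{Sp}_{2g}(\mathbb Z)$, $g\ge2$, agrees on a finite-index subgroup with an algebraic representation $\sigma'$. For a transvection $T$, the unipotent operators $\sigma(T)$ and $\sigma'(T)$ have the same $n$th power for some $n\geq1$. So they are equal. Transvections generate, hence $\sigma=\sigma'$.

Let $F$ have characteristic $p$. Then $\sigma$ kills the $p^r$th powers of primitive transvections, for some $r\ge1$. By Mennicke [Me], these generate the principal congruence subgroup of level $p^r$. The kernel of $\mathrm{Sp}_{2g}(\mathbb Z/p^r)\to\mathrm{Sp}_{2g}(\mathbb F_p)$ is a normal $p$-subgroup, so it acts trivially on an irreducible module. ∎

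### Sharpness

The example is the classical theta representation. We compute its scalar $z$.

**Proposition 7.1.** *For $g\ge4$ there is a homomorphism $\mathrm{Mod}(\Sigma)\to\mathrm{PGL}_{2^g}(\mathbb C)$ with finite image and no linear lift.*

*Proof.* Consider the complex algebra with generators $w(x)$, for $x\in H_1(\widehat\Sigma;\mathbb Z)$, and relations
$$w(x)w(y)=i^{\langle x,y\rangle}w(x+y),\qquad w(2x)=1.$$
A symplectic basis identifies it with $M_2(\mathbb C)^{\otimes g}$, with a pair of anticommuting involutions generating each factor.

The group $\mathrm{Sp}_{2g}(\mathbb Z)$ acts by automorphisms that permute the finite set $\{\pm w(x)\}$. Automorphisms of a matrix algebra are inner. We thus obtain a projective representation of dimension $2^g$ with finite image.

For a nonseparating curve $c$, put
$$t_c=e^{\pi i/4}\,\frac{1-iw(c)}{\sqrt2}.$$
This does not depend on the orientation of $c$, and it is the identity on the $+1$-eigenspace of $w(c)$. Conjugation by $t_c$ fixes $w(y)$ if $\langle c,y\rangle$ is even, and sends it to $-iw(c)w(y)$ otherwise. In both cases the result is $w(y+\langle c,y\rangle c)$. So the $t_c$ are lifts of the twists, and they satisfy (1).

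The seven curves of a lantern have classes in the span of three pairwise orthogonal members of a symplectic basis. The three corresponding involutions have a common nonzero fixed vector, and all seven lifts fix it. So the lantern relation holds exactly, and the $t_c$ are the normalized lifts of Lemma 3.1.

In the chain relation, $w(d)=w(e)=w(a)w(c)$, and this involution commutes with $w(a)$, $w(b)$ and $w(c)$. On its $+1$-eigenspace we have $t_d=t_e=1$ and $t_c=t_a$. The operators $I=-iw(a)$ and $J=-iw(b)$ anticommute and have square $-1$. Hence
$$t_at_bt_a=e^{3\pi i/4}\,\frac{I+J}{\sqrt2}.$$
Its fourth power is $-1$. So $z=-1$, and there is no linear lift. ∎

### Proof of the Corollary

(1) This is immediate from Theorem A.

(2) In dimension less than $2^g$, the image of $\mathcal I(\Sigma)$ is nilpotent. But $\mathcal I(\Sigma)$ contains nonabelian free groups.

(3) Theorem A(1) and Proposition 7.1 give the first statement. A projective unitary representation of dimension $d<2^g$ lifts, and the lift has determinant one because the group is perfect. So the lift takes values in $\mathrm{SU}(d)$. Dehn twists are then both unitary and unipotent, hence trivial. The representation of Proposition 7.1 is nontrivial, and it is unitarizable because its image is finite.

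(4) For $g\ge7$ we have $\binom{2g}2-1<2^g$. The three smallest irreducible algebraic representations of $\mathrm{Sp}_{2g}(\mathbb C)$ have dimensions $1$, $2g$ and $\binom{2g}2-1$ (see [KSZZ, §4]). This gives the first statement.

Now let $\Sigma$ be closed, let $V$ be a module in this range, and let $\mathfrak a$ be the augmentation ideal of $\mathbb C[\mathcal I(\Sigma)]$. The quotients $V_r=\mathfrak a^rV/\mathfrak a^{r+1}V$ are $\mathrm{Sp}_{2g}(\mathbb Z)$-modules with unipotent transvections. By the superrigidity argument above they are algebraic, hence direct sums of copies of $\mathbb C$ and $H$.

Suppose $\mathfrak aV\ne0$. Since $\mathfrak a$ acts nilpotently, $V_1\ne0$. So there is a nonzero equivariant map
$$H_1(\mathcal I(\Sigma);\mathbb C)\to\mathrm{Hom}(V_0,V_1).$$
By Johnson [J], the source is the irreducible module $\Lambda^3H/H$. This module does not occur in $\mathbb C$, $H$ or $H\otimes H$, a contradiction. Thus $V=V_0$. ∎
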